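\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C}\nc{\BZ}{\mathbb Z}\nc{\BR}{\mathbb R}\nc{\BG}{\mathbb G}\nc{\BV}{\mathbb V}
\nc{\CC}{\mathcal C}\nc{\cD}{\mathcal D}\nc{\CE}{\mathcal E}\nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P}\nc{\CU}{\mathcal U}\nc{\CZ}{\mathcal Z}\nc{\sE}{\mathsf E}
\nc{\fa}{\mathfrak a}\nc{\fb}{\mathfrak b}\nc{\fc}{\mathfrak c}\nc{\fd}{\mathfrak d}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fn}{\mathfrak n}\nc{\fp}{\mathfrak p}\nc{\ft}{\mathfrak t}
\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}\nc{\Ext}{\on{Ext}}\nc{\Irr}{\on{Irr}}
\nc{\GL}{\mathrm{GL}}\nc{\SL}{\mathrm{SL}}\nc{\SO}{\mathrm{SO}}\nc{\Sp}{\mathrm{Sp}}
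\nc{\PGL}{\mathrm{PGL}}\nc{\PSp}{\mathrm{PSp}}\nc{\Spin}{\mathrm{Spin}}
\nc{\eq}{\mathrm{eq}}\nc{\mon}{\mathrm{mon}}\nc{\gr}{\mathrm{gr}}
\nc{\ds}{/\!\!/}\nc{\ts}{/\!\!/\!\!/}

\begin{document}

\title{Koszul duality for strongly tempered hyperspherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finkelberg, Ginzburg and Travkin conjectured a Koszul duality between Borel-equivariant and
Borel-monodromic modules over the quantizations of dual hyperspherical varieties. They verified a
numerical form of it for the equivariant slices and the basic classical Lie superalgebras. We prove
the graded Koszul duality itself for all these pairs, including the anomalous and the exceptional
ones. This yields a canonical bijection between the components of the two Lagrangians, and an
integral duality of Weyl group modules. The proof is uniform. It applies to a general class of
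strongly tempered varieties, and to arbitrary monodromy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Dual hyperspherical varieties}
Let $G$ be a connected complex reductive group with a Borel subgroup $B=TN$ and Weyl group $W$.
For a hyperspherical $G$-variety $X$ in the sense of~\cite{bzsv}, with moment map $\mu$, put
$\Lambda_X=\mu^{-1}(\fb^\perp)$. Convolution with the Steinberg variety makes the free abelian group
$H(\Lambda_X)$ on $\Irr\Lambda_X$ into a $W$-module.
Finkelberg, Ginzburg and Travkin~\cite[Conjectures 1.1.1--1.1.3]{fgt} made three predictions for a dual
pair $X,X^\vee$. The sets $\Irr\Lambda_X$ and $\Irr\Lambda_{X^\vee}$ should have the same size, and even
be in a distinguished bijection. The two $W$-modules should agree. Finally, the quantizations $QX$ and
$QX^\vee$ should be related by a Koszul duality.

To state the last prediction, fix $\lambda\in\ft^*/X^*(T)$. In the derived category of
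$(B,\lambda)$-equivariant $QX$-modules, let $\CC^X_\eq$ consist of the compact objects, and
$\widehat\CC^X_\eq$ of the bounded complexes with finitely generated cohomology. Let $\CC^X_\mon$ be the
triangulated subcategory of $D(QX)$ generated by the simple equivariant modules $L$. Its completion
$\widehat\CC^X_\mon$ consists of the ind-objects $F$ with $\dim\Ext^\bullet(L,F)<\infty$ for all $L$.
A {\em graded version} of a triangulated category $\CC$ is a triangulated category $\CC^\gr$ with an
autoequivalence $\langle1\rangle$ and a $\langle1\rangle$-invariant exact functor to $\CC$. The image
must generate $\CC$, and the morphisms between the images of $F,F'$ must be
$\bigoplus_n\Hom(F,F'\langle n\rangle)$; for $\widehat\CC_\mon$ this sum is completed.
We say that $X$ and $X^\vee$ are {\em Koszul dual} if there are graded versions and equivalences
\begin{equation}\label{four}
\CC^{X,\gr}_\eq\simeq\CC^{X^\vee,\gr}_\mon,\quad
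\widehat\CC^{X,\gr}_\eq\simeq\widehat\CC^{X^\vee,\gr}_\mon,\quad
\CC^{X,\gr}_\mon\simeq\CC^{X^\vee,\gr}_\eq,\quad
\widehat\CC^{X,\gr}_\mon\simeq\widehat\CC^{X^\vee,\gr}_\eq .
\end{equation}

The main result of~\cite{fgt}, completed by Kononenko~\cite{k}, is the equality
$\sharp\Irr\Lambda_X=\sharp\Irr\Lambda_{X^\vee}$ when $X^\vee$ is the odd part of a basic classical Lie
superalgebra. Braverman, Finkelberg and Travkin~\cite{bft} obtained a $\BZ/2$-graded form
of~\eqref{four} for polarized $X$, assuming the local conjecture of~\cite{bzsv}. Following an
observation of Shtotland, they also inserted a necessary sign twist into the second
prediction~\cite[Conjecture 1.6.1]{bft}. Kapon and Shtotland~\cite{ksh} proved the corrected statement
for two families in type~A. Ma, Qiu, Yun and Zou~\cite{mqyz} computed the $W$-modules for the general
linear and the even orthosymplectic dual pairs.

\subsection{Basic classical Lie superalgebras and equivariant slices}\label{intro table}
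By~\cite[\S\S3.4--3.6]{bzsv}, $X$ is determined by a reductive subgroup $H\subset G$, a commuting
$\mathfrak{sl}_2$-triple $(e,h,f)$, and a symplectic $H$-module $S_X$. We grade $\fg$ by $h$, and put
$U=\exp\fg_{>0}$ and $\Sigma=S_X\oplus\fg_1$. Then $HU$ acts on $\Sigma$ by affine symplectic maps, and
\[X=(T^*G\times\Sigma)\ts HU\cong G\times^H\sE,\qquad \sE\cong S_X\oplus\fg_e/\fh .\]

Table~\ref{tab} lists pairs in which $X^\vee=S$ is a symplectic representation. Rows 1--7 are the pairs
of~\cite[Table 1]{fgt}, and row 8 comes from $D(2,1;\alpha)$. Rows 9--12 are strongly tempered models
studied by Wan and Zhang~\cite{wz}. The subgroup $H$ is embedded diagonally when $G$ is a product.
We have $S_X=0$ except when $m=n$ in row 1, where $S_X=T^*\BC^n$, and in rows 4 and 5, where
$S_X=\BC^{2n}$. Rows 4--6 are anomalous, and there $G^\vee$ is a metaplectic dual group.

\begin{table}[h]
\centering\footnotesize
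\begin{tabular}{r|c|c|c|c|c}
 & $G$ & $H$ & $e$ & $G^\vee$ & $S$\\ \hline
1 & $\GL_n\times\GL_m$ & $\GL_m$ & $(n-m,1^m)$ & $\GL_n\times\GL_m$ & $T^*(\BC^n\otimes\BC^m)$\\
2 & $\SO_{2n+1}\times\SO_{2m}$ & $\SO_{2m}$ & $(2n+1-2m,1^{2m})$ & $\Sp_{2n}\times\SO_{2m}$ & $\BC^{2n}\otimes\BC^{2m}$\\
3 & $\SO_{2n}\times\SO_{2m+1}$ & $\SO_{2m+1}$ & $(2n-1-2m,1^{2m+1})$ & $\SO_{2n}\times\Sp_{2m}$ & $\BC^{2n}\otimes\BC^{2m}$\\
4 & $\Sp_{2n}\times\Sp_{2m}$ & $\Sp_{2m}$ & $(2n-2m,1^{2m})$ & $\SO_{2n+1}\times\Sp_{2m}$ & $\BC^{2n+1}\otimes\BC^{2m}$\\
5 & $\Sp_{2n}\times\Sp_{2m}$ & $\Sp_{2m}$ & $(2n-2m,1^{2m})$ & $\Sp_{2n}\times\SO_{2m+1}$ & $\BC^{2n}\otimes\BC^{2m+1}$\\
6 & $\mathrm G_2\times\SL_2$ & $\SL_2$ & short root & $\mathrm G_2\times\SL_2$ & $\BC^7\otimes\BC^2$\\
7 & $\PSp_6\times\PGL_2$ & $\PGL_2$ & $(3,3)$ & $\Spin_7\times\SL_2$ & $\BC^8\otimes\BC^2$\\ \hline
8 & $\PGL_2^3$ & $\PGL_2$ & $0$ & $\SL_2^3$ & $\BC^2\otimes\BC^2\otimes\BC^2$\\
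9 & $\PGL_6$ & $\PGL_2$ & $(3,3)$ & $\SL_6$ & $\Lambda^3\BC^6$\\
10 & $\PSp_{10}$ & $\PGL_2$ & $(5,5)$ & $\Spin_{11}$ & $\BC^{32}$\\
11 & $\mathrm{PSO}_{12}$ & $\PGL_2$ & $(6,6)$ & $\Spin_{12}$ & $\BC^{32}$\\
12 & $\mathrm E_7^{\rm ad}$ & $\PGL_2$ & $\mathrm E_6$ & $\mathrm E_7^{\rm sc}$ & $\BC^{56}$
\end{tabular}
\medskip
\caption{Koszul dual pairs}\label{tab}
\end{table}

The quantization $QS$ is the Weyl algebra. We always use it with the parameter $\delta$, half the trace of
$\ft^\vee$ on a $B^\vee$-stable Lagrangian subspace. For $X$ we use the following parameter $\lambda_0$.
It is $(\frac12,\ldots,\frac12)$ on the first factor of $G$ in row 5. It is
$(\frac12,\ldots,\frac12)$ on the second factor in rows 4 and 6, and in row 1 for even $n-m$.
Everywhere else it is zero. In row 1 this is only a central renormalization of the quantum moment map.
Let $\varepsilon$ be the character of $W$ with $\varepsilon(s_\alpha)=-1$ if
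$\langle\lambda_0,\alpha^\vee\rangle\in\BZ$, and $\varepsilon(s_\alpha)=1$ otherwise. Outside rows 4--6
it is the sign character.

\begin{thm}\label{table thm}
For each row of Table~\ref{tab} the following hold.

\textup{(a)} $X$, with the parameter $\lambda_0$, is Koszul dual to $S$.

\textup{(b)} There is a canonical bijection $\Irr\Lambda_X\cong\Irr\Lambda_S$.

\textup{(c)} The $\BZ[W]$-modules $H(\Lambda_X)^*$ and $H(\Lambda_S)\otimes\varepsilon$ are isomorphic.

\textup{(d)} Suppose the row is not anomalous. Let $\lambda\in\ft^*=\ft^\vee$ and
$g=\exp(2\pi i\lambda)\in T^\vee$. Then $X$, with the parameter $\lambda_0+\lambda$, is Koszul dual to
the representation $S^g$ of $Z_{G^\vee}(g)^\circ$.
\end{thm}

So all three predictions of~\cite{fgt} hold for these pairs, the second one with a twist. The counts
of~\cite{fgt,k} are not used, and neither is any case of the local conjecture. Part (d) is the form
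that~\cite[Conjecture 1.7.2]{bft} takes for $S$.

\subsection{Walls}
Theorem~\ref{table thm} comes from a general criterion. Let $\pi\colon X\to\fc=\fg^*\ds G$ be the
invariant moment map. We call $X$ {\em strongly tempered} if $H$ is connected and the general fibers of
$\pi$ are free $G$-orbits.

\begin{defn}\label{wall}
A primitive cocharacter $\chi$ of $T$ is a {\em wall} of $X$ if it is conjugate to a cocharacter $\eta$
of $H$ such that $\pi(\sE^\eta)$ is a hypersurface in $\fc$. The wall is {\em $\lambda$-integral} if, for
one such $\eta$, the number $\langle\lambda,\chi\rangle$ is congruent modulo $\BZ$ to half the sum of the
positive weights of $\eta$ in $\Sigma$.
\end{defn}

Let $W_\lambda$ be generated by the reflections $s_\alpha$ with $\langle\lambda,\alpha^\vee\rangle\in\BZ$.
Let $S$ be a symplectic representation of a connected reductive group $G^\vee$, not necessarily the
Langlands dual of $G$, and define $W_\delta$ in the same way. We call $S$ {\em thin} if each line in
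$\ft^{\vee*}$ contains at most two of its weights, counted with multiplicity. We say that $(X,\lambda)$ and $S$
are {\em matched} by a linear isomorphism $\ft^*_\BR\cong\ft^\vee_\BR$ if this isomorphism identifies
\begin{itemize}
\item $W_\lambda$ and its dominant cone with $W_\delta$ and its dominant cone;
\item the kernels of the $\lambda$-integral walls with the kernels of those weights of $S$ that are
not proportional to roots.
\end{itemize}

\begin{thm}\label{main}
Let $X$ be strongly tempered, with no wall proportional to a coroot, and let $S$ be a thin
hyperspherical representation. If $(X,\lambda)$ and $S$ are matched, then they are Koszul dual.
\end{thm}

The conjectures of~\cite{fgt} are more general than this. We do not treat pairs in which neither member
is a representation, nor walls proportional to coroots, which occur for $T^*(\PGL_2/T)$. We check that
dual varieties are matched only for the pairs of Table~\ref{tab}.

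To prove Theorem~\ref{main} we compare the deformed projective $QX$-modules with the semisimple
equivariant complexes of $QS$-modules. Both categories turn out to be determined in codimension one by the
hyperplane arrangement. This strategy goes back to Soergel~\cite{s90} and to
Andersen, Jantzen and Soergel~\cite{ajs}. It was used for real groups by Bezrukavnikov and
Vilonen~\cite{bv}. The correspondence between weight functors and chambers is modeled on Webster's
duality of Higgs and Coulomb branches~\cite{w}. The induction in \S\ref{generation} is a categorical
version of Knop's local structure theorem~\cite{kn}.

\section{Generalities}

\subsection{Quantization}\label{quant}
Let $X$ be hyperspherical. By~\cite[\S\S3.5--3.6]{bzsv}, the general stabilizer is connected, the map
$X\ds G\to\fc$ is finite, $G/H$ is the only closed orbit in $\pi^{-1}(0)$, and $G/HU$ is spherical.
There is a commuting action of $\BG_m$ for which $\mu$ has weight 2. Hence the moment map of a subtorus
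of $G$ vanishes on the fixed locus of this subtorus, where it is locally constant.

We put $QX=(D(G)\otimes\on{Weyl}(\Sigma))\ts HU$, where $\fh$ maps to the Weyl algebra by
symmetrization. The Kazhdan filtration of $QX$ is bounded below on each $G$-isotypic component, and
$\on{gr}QX=\BC[X]$. Moreover, $QX$-modules are the same as $HU$-equivariant
$D(G)\otimes\on{Weyl}(\Sigma)$-modules. For the reduction by $U$ these are the theorems of Gan--Ginzburg
and Skryabin~\cite{gg}, and the remaining reduction is by a free action of a reductive group on an affine
variety. Locally on $G/HU$ such modules are $D$-modules on a smooth variety. So $QX$ is noetherian of
finite global dimension.

\subsection{Relevant orbits}
We extend the description of~\cite[Remark 4.3.2]{fgt}. Choose a point $y$ in each of the finitely many
$B$-orbits in $G/HU$. Its stabilizer $B_y$ is triangularizable, so the linear part of its action on
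$\Sigma$ preserves a Lagrangian subspace $\ell_y$. We get a $B$-equivariant map
\[q\colon X\to G\times^{HU}\Sigma\to Y:=\bigsqcup_yB\times^{B_y}(\Sigma/\ell_y),\]
which is a morphism over each piece. In a $B$-orbit $O\subset Y$ choose a point $z\in\Sigma/\ell_y$,
moving $y$ if necessary, such that $B_z=D_O\ltimes N_z$ with $D_O\subset T$. Put $\fd_O=\on{Lie}D_O$.

A point of $q^{-1}(z)$ is a point of the affine space $z+\ell_y$, together with an extension to $\fg$ of
its moment value for the stabilizer of $y$ in $G$. The moment map of $B_y$ is affine on $z+\ell_y$. Its
image is the set of all extensions of one character $\psi_z$ of $\fb_z$, and $\psi_z$ vanishes on $\fd_O$.
The orbit $O$ is {\em relevant} if $\psi_z=0$. For $\xi\in\ft^*$ we obtain:
\begin{itemize}
\item[$(*)$] The set $\{x\in q^{-1}(z):\mu(x)|_\fb=\xi\}$ is nonempty iff $O$ is relevant and
$\xi\in\fd_O^\perp$. In that case it is an affine bundle over an affine space, it has dimension
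$\frac12\dim X-\dim O$, and it contains a $D_O$-fixed point.
\end{itemize}

\begin{lem}\label{finite}
There are finitely many relevant orbits. The components of $\Lambda_X$ are the closures $\Lambda_O$ of
the sets $\Lambda_X\cap q^{-1}(O)$ for relevant $O$.
\end{lem}

\begin{proof}
By $(*)$ it suffices to show that $\Lambda_X$ is isotropic. The variety $\Lambda_X\cap G/H$ is isotropic
by~\cite[Theorem 3.3.7]{cg}. For $\chi\in X_*(T)$ let $Z_\chi$ be the set of points of $\Lambda_X$ that have
a $\chi$-limit in $G/H$. The symplectic form on $Z_\chi$ is pulled back by the limit map, so it is zero.
Then $B\cdot Z_\chi$ is isotropic too, since the moment map of $B$ vanishes on it.

By the Hilbert--Mumford criterion, any $x\in\Lambda_X$ has a limit in $G/H$ under some cocharacter of $G$.
We may conjugate this cocharacter inside its parabolic subgroup, which shares a maximal torus with $B$.
Hence the countably many sets $B\cdot Z_\chi$ cover $\Lambda_X$.
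\end{proof}

\subsection{Stabilizers}\label{stab}
Suppose that $X$ is strongly tempered. Then $X\ds G=\fc$ and $\dim X=\dim G+\dim T$. The fiber
$\pi^{-1}(0)=G\cdot\Lambda_X$ has dimension at most $\dim G/B+\frac12\dim X=\dim G$. By homogeneity
$\pi$ is equidimensional, hence flat. If $X$ is a hyperspherical representation, then again $X\ds G$ is an
affine space, the quotient map is flat, and its general fibers contain dense orbits~\cite{kn}.

\begin{prop}\label{connected}
If $X$ is strongly tempered or a hyperspherical representation, then $D_O$ is connected for every
relevant orbit $O$.
\end{prop}

\begin{proof}
We first show that closed orbits have connected stabilizers; compare the untwisted varieties
of Losev~\cite{lo}. Let $f\in\BC[X]^G$ be irreducible. If its divisor on $X$ were divisible by $k>1$, then
adjoining $f^{1/k}$ would give a $G$-equivariant \'etale cover of $X$. This cover would be connected,
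because $\BC(X)^G$ is algebraically closed in $\BC(X)$. But $X=G\times^H\sE$ has no such cover, as $H$ is
connected.

Let $Gx$ be closed, and let $V$ be a connected Luna slice at $x$, so that $V\ds G_x\to X\ds G$ is
\'etale~\cite{lu1}. The group $\Gamma=\pi_0(G_x)$ acts on $V\ds G_x^\circ$ and fixes the image of $x$. This
action is faithful. Indeed, the general fibers of $G\times^{G_x^\circ}V\to V\ds G_x^\circ$ are irreducible,
and an orbit with connected stabilizer has no nontrivial connected equivariant cover. If $\Gamma\ne1$, then
$V\ds G_x^\circ\to V\ds G_x$ is ramified along a divisor, by purity of the branch locus. By
equidimensionality, the pullback of that divisor to $G\times^{G_x}V$ is divisible by the ramification
index. This contradicts the previous paragraph, so $G_x$ is connected.

Now let $t\in D_O$, and let $\xi\in\fd_O^\perp$ be very general. By $(*)$ there is $x\in X^t$ with
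$\mu(x)|_\fb=\xi$. Put $M=Z_G(t)^\circ$, and take $x'$ in the closed $M$-orbit of $\overline{Mx}$.
Then $Gx'$ is closed by Luna's criterion~\cite{lu2}. So $t$ lies in a torus $T'\subset G_{x'}$, and after
conjugation in $M$ we have $T'\subset T$. Since $\mu(x')$ vanishes on $\ft'$, its semisimple part is
$M$-conjugate to an element of $\ft'^\perp\subset\ft^*$. That element is conjugate to $\xi$ under the Weyl
group of $M$, which fixes $t$. So we may assume $\xi|_{\ft'}=0$. As $\xi$ is very general, this gives
$\ft'\subset\fd_O$, and $t\in D_O^\circ$.
\end{proof}

\subsection{Simple modules}\label{simples}
Let $X$ be as in Proposition~\ref{connected}. Over the orbit $By$, a $(B,\lambda)$-equivariant $QX$-module
is a $(B_y,\lambda)$-equivariant module over $\on{Weyl}(\Sigma)$. This is an exponentially twisted
$D$-module on $\Sigma/\ell_y$, equivariant with the parameter $\lambda-\frac12\on{tr}_{\ell_y}$. Its fiber
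at $z$ vanishes unless $O$ is relevant and this parameter integrates to a character of $D_O$. We call such
orbits {\em $\lambda$-integral}. Each of them carries exactly one irreducible equivariant connection.
Hence the simple equivariant modules are the intermediate extensions $L_O$ from the $\lambda$-integral orbits.
The same classification holds over any algebraically closed extension of $\BC$.

The characteristic cycle of $L_O$ is $[\Lambda_O]$ plus components over smaller orbits. Here orbits are
compared first in $G/HU$, and then in $\Sigma/\ell_y$. Suppose that all relevant orbits are
$\lambda$-integral, as is the case for $(S,\delta)$. Then characteristic cycles identify the Grothendieck
group with $H(\Lambda_X)$. By triangularity, $L_O\mapsto\Lambda_O$ is the only bijection taking each simple
module to a component of its singular support. So this bijection does not depend on our choices.

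\begin{lem}\label{corank}
Let $X$ be strongly tempered. Exactly one relevant orbit has $\fd_O=0$. A primitive cocharacter $\chi$ is
a $\lambda$-integral wall iff $\fd_O=\BC\chi$ for some $\lambda$-integral orbit $O$.
\end{lem}

\begin{proof}
For very general $\xi\in\ft^*$ the set $\mu^{-1}(\xi+\fb^\perp)$ is a single $B$-orbit. By $(*)$ this gives
the first claim. By $(*)$ again, the relevant orbits with $\fd_O=\BC\chi$ are those that contain $q(x)$ for a
$\chi$-fixed point $x$ with $\mu(x)|_\fb$ very general in $\chi^\perp$. A component of $X^\chi$ contains
such points iff its image in $\fc$ is a hypersurface. The components of $X^\chi$ are translates of the sets
$Z_G(\eta)\cdot\sE^\eta$, for $\eta$ conjugate to $\chi$. Finally, the trace of $\eta$ on any stable
Lagrangian subspace of $\Sigma$ is congruent modulo 2 to the sum of its positive weights.
\end{proof}

\subsection{Categories attached to an arrangement}\label{arr}
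Let $W^\circ$ be a finite reflection group in a real vector space $\fa$, with a chosen dominant cone.
Let $\Xi$ be a finite $W^\circ$-stable set of hyperplanes, none of which is a mirror of $W^\circ$.
A {\em chamber} is a chamber of $\Xi$. Let $R$ be the ring of formal power series on $\fa_\BC$. We view
hyperplanes as prime ideals of $R$. For an $R$-linear category $\CP$ and a prime $\fp$, let $\CP_\fp$ be the
idempotent completion of $\CP\otimes_RR_\fp$.

Let $s$ be a simple reflection with mirror $\alpha=0$. Suppose that the monoidal category of $R$-bimodules
generated by $B_s=R\otimes_{R^s}R$ acts on $\CP$, extending the action of $R$. Then $B_s$ acts by a
self-adjoint functor $\theta_s$. After inverting $\alpha$ we have $\theta_s=\on{id}\oplus\sigma_s$, where
$\sigma_s$ is an $s$-semilinear equivalence.

\begin{defn}
A {\em category of type $(W^\circ,\Xi)$} is an idempotent complete additive $R$-linear category $\CP$ with
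finitely generated reflexive $\Hom$ modules, and with such an action for each simple reflection, subject to
the following conditions.
\begin{itemize}
\item[(P1)] If $\fp\notin\Xi$ has height at most one, then $\CP_\fp$ is equivalent to the category of free
$R_\fp$-modules of finite rank. The case $\fp=0$ defines the {\em rank} of an object.
\item[(P2)] If $\fp=(\chi)\in\Xi$, then $\CP_\fp$ is equivalent to the category of finitely generated
projective modules over
$\left(\begin{smallmatrix}R_\fp&\chi R_\fp\\R_\fp&R_\fp\end{smallmatrix}\right)$. Its two indecomposable
objects are {\em labeled} by the two sides of the hyperplane, and $\sigma_s$ acts on the labels by $s$.
\item[(P3)] For each chamber $C$ meeting the dominant cone there is an object $M_C$ of rank one, whose
labels are the half-spaces containing $C$. These objects generate $\CP$ under the functors $\theta_s$,
direct sums and direct summands.
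\end{itemize}
\end{defn}

\begin{prop}\label{unique}
Between two categories $\CP,\CP'$ of type $(W^\circ,\Xi)$ there is an $R$-linear equivalence preserving the labels.
It is unique up to isomorphism, and it commutes with each $\theta_s$ up to isomorphism.
\end{prop}

\begin{proof}
Let $\CP^\sharp\supset\CP$ be the category of $R$-linear functors from $\CP^{\rm op}$ to finitely generated
reflexive $R$-modules. The functors $\theta_s$ extend to it. A reflexive module is the intersection of its
localizations in height one, and the rings in (P1) and (P2) are hereditary. So an object of $\CP^\sharp$ is
an object of $\CP_0$ with extensions to all $\CP_\fp$ of height one, almost all of which come from a single
object of $\CP$. Since $R$ is factorial, for every chamber $C$ there is an object $M_C\in\CP^\sharp$ of rank
one labeled by $C$, and it is unique up to isomorphism.

Let $\Delta$ be the product of the equations of the hyperplanes in $\Xi$. Let $\mathcal R$ be the category
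of pairs of finitely generated reflexive modules $F^-\subset F^+$ with $\Delta F^+\subset F^-$. A generator of
$\Hom(M_C,M_{-C})$ defines a functor
\[\BV_C\colon\CP^\sharp\to\mathcal R,\qquad F\mapsto\big(\Hom(M_{-C},F)\subset\Hom(M_C,F)\big).\]
It is an equivalence, because it is one at each prime of height one. Fixing $C$, we obtain an equivalence
$\Phi\colon\CP^\sharp\to\CP'^\sharp$ preserving the labels. Any equivalence preserving the labels takes
$M_{\pm C}$ to $M'_{\pm C}$, so it satisfies $\BV'_C\Phi\cong\BV_C$ for every $C$. This proves uniqueness.

Fix $s$, and choose $C$ meeting its mirror, so that $sC=C$. We claim that
\begin{equation}\label{theta}
\BV_C\,\theta_s\cong R\otimes_{R^s}\BV_C .
\end{equation}
Granting this, $\Phi$ commutes with $\theta_s$, and then it identifies $\CP$ with $\CP'$ by (P3).

Put $M=M_C$ and $I=\Hom(M,\theta_sM)$. The actions of $R$ on the two copies of $M$ make $I$ a
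$B_s$-module. At the height one primes other than $(\alpha)$ we have $\sigma_sM\cong M$, so $I$ is free of
rank one over $B_s$ there. At $(\alpha)$ we have $\theta_sM\cong M^2$ by (P1). Hence
$I^2\cong\Hom(M,\theta_s\theta_sM)\cong\Hom(M,\theta_sM)\otimes_{R^s}R$ is free over $B_s$ at $(\alpha)$,
and so is $I$. Now $B_s$ is the ring of pairs in $R\times R$ congruent modulo $\alpha$. Therefore
\[I\cong\{(a,b)\in R^2:\ \bar a=g\bar b\},\]
where the bar denotes reduction modulo $\alpha$, and $g\in\on{Frac}(R/\alpha)^\times$ is determined by $I$
up to a unit of $R/\alpha$. Exchanging the two actions of $R$ does not change $g$, while passing to the
$R$-dual replaces $g$ by $-1/g$. The module $\Hom(\theta_sM,M)$ is obtained from $I$ in the first way, by
self-adjointness. It is also obtained in the second way, since $\theta_sM\cong M^2$ in codimension one.
Thus $g^2$ is a unit. So $g$ is a unit, and $I$ has a free generator $n$ over $B_s$.

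The map $R\otimes_{R^s}\Hom(M,F)\to\Hom(M,\theta_sF)$, $a\otimes f\mapsto a\,\theta_s(f)\,n$, is bijective
in codimension one, hence bijective. At a prime in $\Xi$, the submodule $F^-$ consists of the maps that
factor through a sum of copies of $M_{-C}$. This condition is preserved by $\sigma_s$, which
proves~\eqref{theta}.
\end{proof}

\section{Koszul duality}

\subsection{Setup}\label{setup}
In this section we prove Theorem~\ref{main}. We take $\fa=\ft^*_\BR=\ft^\vee_\BR$ and
$W^\circ=W_\lambda=W_\delta$, and we let $\Xi$ be the common arrangement.

We need less than hypersphericity of $S$. Call a symplectic representation {\em admissible} if it has
finitely many relevant orbits, all with connected stabilizers. A relevant orbit $O$ carries
$\sharp\pi_0(D_O)$ simple modules. So admissibility means that $\dim\Lambda_S=\frac12\dim S$ and that the
number of simple equivariant modules is $\sharp\Irr\Lambda_S$. In particular it does not depend on the chosen
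Lagrangian subspace. Hyperspherical representations are admissible by Lemma~\ref{finite} and
Proposition~\ref{connected}. An admissible representation has no zero weights, since all torus-fixed
points of $S/\ell$ are relevant and lie in distinct orbits. From now on we assume only that $S$ is thin and
admissible.

\subsection{Strongly tempered side}\label{slice side}
Put $A=QX$ and $\CU=U(\fg)$, and let $Z$ be the center of $\CU$. We have $A^G=Z$, since this holds for the
associated graded algebras. The algebra $A$ is simple: a two-sided ideal is $G$-stable, and its associated
graded is a Poisson ideal of $\BC[X]$.

Let $\epsilon\colon\ft\to R$ be the tautological weight, and let $\nu$ run through $\lambda+\rho+X^*(T)$.
Let $\CO$ be the category of finitely generated $A\otimes R$-modules $F=\bigoplus_\nu F_\nu$ such that $\fn$
acts locally nilpotently and $\ft$ acts on $F_\nu$ by $\nu-\rho+\epsilon$. Let $\CP\subset\CO$ consist of the
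projective objects. Put $M_\nu=A\otimes_\CU\Delta_R(\nu)$, where $\Delta_R(\nu)$ is the Verma module with
highest weight $\nu-\rho+\epsilon$. It is projective if $\nu$ is dominant for $W_\lambda$.

We recall some facts about the deformed category $\CO$ of $\fg$, see~\cite{bg,s90,s92,vu}. Fix a regular
dominant $\nu_0$, and identify $R$ with the completion of $Z$ at $\nu_0$. Tensoring with $\Delta_R(\nu_0)$ is
an equivalence from the Harish-Chandra bimodules completed on the right at $\nu_0$ to this category.
Right tensoring with the wall-crossing bimodules gives an action as in \S\ref{arr} for each simple reflection of
$W_\lambda$. The functors $\theta_s$ commute with $A\otimes_\CU-$, so they act on $\CO$ and on $\CP$.
The module $\theta_s\Delta_R(\nu)$ is an extension of $\Delta_R(\nu)$ and $\Delta_R(s\nu)$. Hence
$\sigma_sM_\nu\cong M_{s\nu}$ away from the mirrors. Moreover, for regular dominant $\nu$ and $w\in W_\lambda$,
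the projective cover of $\Delta_R(w\nu)$ is a summand of some $\theta_{s_1}\cdots\theta_{s_k}\Delta_R(\nu)$.

In terms of bimodules, $\CP$ is generated by the objects $(A\otimes V)\otimes_ZR$, for finite dimensional
$G$-modules $V$. The $\Hom$ module between two of them is $(A\otimes\Hom(V,V'))^G\otimes_ZR$. It is free of
finite rank, because $\pi$ is flat. In particular $\End M_\nu=R$ for regular dominant $\nu$.
The simple objects of $\CO$ are the finitely many modules $L_O$. So $\CO$ is the category of finitely
generated right modules over $\End P$, where $P$ is a minimal projective generator.

The algebra $\End P$ has finite global dimension. Indeed, by \S\ref{quant} the bimodule corresponding to
$L_O$ has a finite resolution by summands of bimodules $A\otimes V$, and we can apply the exact functor
$-\otimes_ZR$.

\begin{prop}\label{left}
The category $\CP$ is of type $(W^\circ,\Xi)$.
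\end{prop}

\begin{proof}
Let $\fp$ have height at most one, and let $k$ be an algebraic closure of its residue field. The simple
modules over $\End P\otimes_Rk$ are the simple $(B,\lambda+\epsilon)$-equivariant $A\otimes k$-modules.
An element of $\ft\subset R$ is constant modulo $\fp$ only if it lies in $\fp$. So these modules correspond to the
$\lambda$-integral orbits with $\fd_O\subset\fp$. By Lemma~\ref{corank} there is exactly one of them for
$\fp\notin\Xi$, and there are at least two for $\fp\in\Xi$. In the first case $M_{\nu_0}$ generates $\CP_\fp$.
This proves (P1).

Let $\CZ_\gamma$ be the part of weight $\gamma$ of the algebra $(A/A\fn)^N$. Then
$\Hom(M_{\nu+\gamma},M_\nu)=\CZ_\gamma\otimes_{U(\ft)}R$, where $U(\ft)\to R$ is the Taylor expansion at
$\nu-\rho$. Taking $\nu=\nu_0$ we see that $\CZ_0$ has rank one. So all the $M_\nu$ have rank one, and they are
isomorphic in $\CP_0$. Hence for each $\gamma\in X^*(T)$ there are elements of $\CZ_\gamma$ and
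$\CZ_{-\gamma}$ whose product is a nonzero polynomial $b_\gamma\in U(\ft)$.

Let $\fp=(\chi)\in\Xi$. This is not a mirror, so every $M_\nu$ is an indecomposable object of $\CP_\fp$.
We have $M_{\nu+\gamma}\cong M_\nu$ in $\CP_\fp$ unless $b_\gamma$ vanishes on $\nu-\rho+\chi^\perp$, and this
happens for only finitely many values of $\chi(\nu)$. Let $\gamma$ run through a basis of $X^*(T)$ on which
$\chi$ takes the values $1,0,\ldots,0$. We find $c>0$ such that all the $M_\nu$ with
$\pm\on{Re}\chi(\nu)>c$ are isomorphic to one object $M_\pm\in\CP_\fp$. We take one $c$ for all of $\Xi$.
Call $\nu$ {\em deep} if it is regular and $|\on{Re}\chi(\nu)|>c$ for all $(\chi)\in\Xi$.

The weights that are not deep lie on finitely many hyperplanes, so some nonzero $f\in Z$ vanishes on all of
them. A simple object $L\in\CO$ is a union of $\fg$-modules from the ordinary category $\CO$. On each block
of that category, $Z$ acts through a local algebra of dimension at most $\sharp W$~\cite{s90}. Since $A$ is
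simple, $f^{\sharp W}L\ne0$. So $L$ has a highest weight subquotient with deep parameter, and $L$ is a
quotient of some $\theta_{s_1}\cdots\theta_{s_k}M_\nu$ with $\nu$ deep and dominant. Thus these $M_\nu$
generate $\CP$.

It follows that $\CP_\fp$ is generated by $M_+$ and $M_-$. These are not isomorphic, by the count of simple
modules. So
$\End(M_+\oplus M_-)\cong\left(\begin{smallmatrix}R_\fp&\chi^dR_\fp\\R_\fp&R_\fp\end{smallmatrix}\right)$
with $d\ge1$. The lattices of rank one over this ring are $J_0,\ldots,J_d$, of which only $J_0$ and $J_d$ are
projective. For $0<i<d$ there are exact sequences $0\to J_{d-i}\to J_0\oplus J_d\to J_i\to0$. As the global
dimension is finite, $d=1$. We label $M_\pm$ by the half-space $\pm\chi>0$. Then (P2) follows from
$\sigma_sM_\nu\cong M_{s\nu}$. For (P3) we take $M_C=M_\nu$ with $\nu$ deep, dominant and
$\on{Re}\nu\in C$.
\end{proof}

\subsection{Linear side}\label{linear side}
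In \S\S\ref{linear side}--\ref{formality} we write $G,B,N,T,W$ for the groups on the side of $S$.
Put $\cD=\widehat\CC^S_\eq$. If no weight of $S$ is proportional to a root $\beta$, then
$\langle\delta,\beta^\vee\rangle\in\BZ$, and we call $\beta$ {\em integral}. Otherwise, by thinness, the
weights proportional to $\beta$ are $\pm\beta/2$, and $\langle\delta,\beta^\vee\rangle\in\frac12+\BZ$. We call
such roots {\em anomalous}. They are the long roots of certain symplectic factors of $G$.

The class of $\delta$ is $W$-invariant, so the twisted Hecke category~\cite{ly} acts on $\cD$. Let $\nabla_w$
be the convolution with the costandard object, that is, the $*$-averaging of the translate by $\dot w$,
shifted by the length $l(w)$. It is an equivalence, and
\begin{equation}\label{adj}
\Ext^\bullet_B(F,\nabla_wF')=\Ext^{\bullet+l(w)}_T(F,\dot wF').
\end{equation}
For an integral simple reflection $s$ of $W$, let $\theta_s$ be the convolution with the IC sheaf of the
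minimal parabolic subgroup $P_s$. It comes from an action as in \S\ref{arr}, and there are triangles
$\theta_s\to\nabla_s\to\on{id}$ and $\on{id}\to\nabla_s^{-1}\to\theta_s$. For anomalous $s$ the costandard
object is clean. Then $\theta_s:=\nabla_s$ is a $t$-exact $s$-semilinear involution. Each remaining simple
reflection of $W^\circ$ has the form $s'ss'$, where $s'$ is anomalous and $s$ is its neighbor. To it we attach
the functor $\theta_{s'}\theta_s\theta_{s'}$.

For a chamber $C$ of the arrangement of all weights of $S$, let $S_C$ be the sum of the weight spaces
positive on $C$. Let $F_C=QS/QS\cdot S_C$ be the Fock module. It is $(T,\delta)$-equivariant, and it lies
in $\cD$ if $C$ meets the dominant cone of $W$; we then call $C$ dominant. By the K\"unneth formula and the
case of the affine line,
\begin{equation}\label{fock}
\Ext^\bullet_T(F_C,F_{C'})=H_T^\bullet[-d(C,C')],
\end{equation}
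where $d(C,C')$ is the number of separating hyperplanes. The composite of the generators in the two directions
is, up to a scalar, the product of the equations of these hyperplanes.

Let $\CP^\vee$ consist of the summands of sums of shifts of the objects $\theta_{s_1}\cdots\theta_{s_k}F_C$,
for dominant $C$ and simple reflections $s_i\in W$. The morphisms in $\CP^\vee$ are $\prod_i\Ext^i_B$.
These objects are semisimple complexes. Indeed, anomalous functors preserve simple modules. For integral $s$
there is a dominant $C$ with $sC=C$. Then $S_C$ is $P_s$-stable, and $\theta_s$ is a proper direct image of
exponentially twisted $D$-modules on $S/S_C$. So the decomposition theorem~\cite{mo} applies.

\begin{prop}\label{right}
The category $\CP^\vee$ is of type $(W^\circ,\Xi)$, and its $\Hom$ modules are free. The module
$\Ext^\bullet(F_C,\theta_{s_1}\cdots\theta_{s_k}F_{C'})$ lies in the degrees congruent modulo $2$ to
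$d(C,C')$ plus the number of integral $s_i$.
\end{prop}

\begin{proof}
The parity of $d(C,wC)$ does not depend on $C$. It defines a homomorphism $a\colon W\to\BZ/2$, which is
nonzero on a reflection iff the reflection is anomalous. By~\eqref{adj} and~\eqref{fock},
$\Ext^\bullet(F_C,\nabla_wF_{C'}[j])$ is free and has parity $d(C,C')+a(w)+l(w)+j$. For integral $s$ the
functor $\theta_s\nabla_w$ is an extension of $\nabla_{sw}$ and $\nabla_w[\pm1]$. For anomalous $s$ it is
$\nabla_{sw}$. This gives the parity statement, and all the connecting maps vanish. Freeness follows, for all
$\Hom$ modules by self-adjointness.

For (P1), fix a dominant $C$ and use the model $Y=S/S_C$, in which $F_C$ is the $\delta$-module at
$i\colon\{0\}\to Y$. Let $\fp\notin\Xi$ have height at most one. Complexes on a relevant orbit $O$ vanish
after localization at $\fp$, unless $\fd_O$ contains the zero set of $\fp$. For $O\ne\{0\}$ this would force
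$O$ to contain a vector of weight $-\beta/2$, with $\beta$ anomalous and $\fp=(\beta)$. By $(*)$ this vector
would lift to $\Lambda_S\cap(S_{\beta/2}\oplus S_{-\beta/2})=S_{\beta/2}$, which maps to zero in $Y$.
So $i_*i^!F\to F$ is invertible at $\fp$. For $F\in\CP^\vee$ the module $\Ext^\bullet(F_C,F)$ is free, so
$i_*i^!F$ is a sum of shifts of $F_C$. This proves (P1).

For (P2), we embed $\cD$ fully faithfully into the $T$-equivariant category, and invert the roots.
The localization theorem on $P_s/B$ identifies $\nabla_sF$ with $\dot sF$ up to shift. For integral $s$ it
also identifies $\sigma_sF$ with $\dot sF$. Hence $\CP^\vee_\fp$, for $\fp\in\Xi$, is generated by all the
$F_C$, and (P2) follows from~\eqref{fock}.

For (P3), we move the anomalous functors to the right end of a word. Applied to the dominant $F_C$, they give
objects of rank one, labeled by all the chambers that meet the dominant cone of $W^\circ$.
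\end{proof}

Let $L$ be the sum of the simple modules lying in $\CP^\vee$, and put $\CE=\Ext_B^\bullet(L,L)$.
By Propositions~\ref{unique}, \ref{left} and~\ref{right},
\begin{equation}\label{iso}
\CP\simeq\CP^\vee,\qquad\End P\cong\widehat\CE:=\prod_i\CE^i .
\end{equation}
In particular $\CE$ has finite global dimension.

\subsection{Generation}\label{generation}
We now show that $L$ contains every simple module.

\begin{lem}\label{indec}
Let $S$ be admissible, not necessarily thin. Then $\cD$ is not a direct sum of two nonzero triangulated
subcategories stable under all the functors $\nabla_s$.
\end{lem}

\begin{proof}
We use induction on $\dim S$. Suppose first that $\mu(v)\ne0$ for every $B$-eigenvector $v\in S$. Then each
highest weight is half of a root and has multiplicity one. So $S$ is a sum of tautological representations
of distinct symplectic factors. In this case $\Lambda_S$ is a linear subspace, and there is only one simple
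module.

Otherwise let $v$ be a $B$-eigenvector of weight $\gamma$ with $\mu(v)=0$. Let $P_v$ be the stabilizer of
the line $\BC v$, and let $M_0$ be the kernel of $\gamma$ on its Levi subgroup. The subspace $I=\fg v$ is
isotropic and $P_v$-stable. The unipotent radical of $P_v$ acts simply transitively on the hyperplane $v=1$
in $I^*$. So the open set $\{v\ne0\}\subset I^*$ is $P_v/M_0=B/B_0$, where $B_0=B\cap M_0$.
Choose a $B$-stable Lagrangian subspace $\ell\supset I$, and put $S'=I^\perp/I$ and $\ell'=\ell/I$. We get an
open embedding
\[j\colon B\times^{B_0}(S'/\ell')=\{v\ne0\}\hookrightarrow S/\ell,\]
which matches the relevant orbits and their stabilizers. The origin of $S'/\ell'$ is relevant, so $B_0$ is
connected. Hence $\gamma$ is primitive, $M_0$ is connected, and $S'$ is an admissible representation of $M_0$.

The functor $j_*$ embeds the category $\cD'$ of $(M_0,S')$ into $\cD$. Its image is closed under summands,
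and it commutes with $\nabla_s$ for the simple roots of $M_0$. Suppose that $\cD=\cD_1\oplus\cD_2$ is a
decomposition as in the lemma. By induction we may assume $j_*\cD'\subset\cD_2$, and then $j^*\cD_1=0$.
Let $V\subset S$ be the set of vectors acting locally nilpotently on all the simple modules of $\cD_1$. Such
vectors commute with each other. So $V$ is a $B$-stable isotropic subspace, and it contains $v$.

We claim that $V$ contains all the vectors $\dot wv$. Let $u=\dot wv\in V$, and let $s=s_\beta$ be a simple
reflection with $n=\langle w\gamma,\beta^\vee\rangle>0$. Let $J$ be the module generated by $u$ over the Levi
subgroup $G_\beta$ of $P_s$. If $J$ were not isotropic, we would have $w\gamma=n\beta/2$ with $n$ odd. The
case $n=1$ contradicts $\mu(u)=0$, and $n\ge3$ contradicts the primitivity of $\gamma$. So $J$ is isotropic,
and a simple module $F\in\cD_1$ has derived fibers $F_z$ at the points $z\in J^*$. They vanish when
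$u(z)\ne0$.

Suppose that $F_z\ne0$ for some $z\ne0$, and let $z'\in G_\beta z$ be general. The fiber $(\nabla_sF)_{z'}$ is
the direct image of the family of fibers of $F$ at the points $\dot s^{-1}x^{-1}z'$, where $x$ runs through
the root subgroup of $\beta$. This family is nonzero. It has finite support, because $u$ vanishes at only
finitely many of these points. So $(\nabla_sF)_{z'}\ne0$, although $u(z')\ne0$. This contradiction shows that
$J\subset V$, and the claim follows by induction on $l(w)$.

Being $B$-stable, $V$ then contains the $G$-module $V_0$ generated by $v$. Write
$S=V_0\oplus V_0^*\oplus S_1$. By Kashiwara's lemma, a simple $F\in\cD_1$ is $\delta_0\boxtimes F_1$, where
$\delta_0$ is the $\delta$-module on $V_0^*$. The simple module $\BC[V_0^*]\boxtimes F_1$ has a nonzero
$\Ext$ to $F$, so it lies in $\cD_1$. But $v$ acts on it injectively, a contradiction.
\end{proof}

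\begin{prop}\label{all}
Every simple module in $\cD$ belongs to $\CP^\vee$.
\end{prop}

\begin{proof}
Let $\cD_1$ be the triangulated subcategory generated by $L$, and let $\cD_2$ be its right orthogonal. Both are
stable under $\nabla_s^{\pm1}$ and $\theta_s$. For $F\in\cD$, the $\CE$-module $\Ext^\bullet(L,F)$ is
finitely generated and has finite projective dimension. Induction on this dimension gives a triangle
$F_1\to F\to F_2$ with $F_i\in\cD_i$.

Let $F\in\cD_2$. By~\eqref{adj} we have $\Ext_T^\bullet(F_C,F)=0$ for every chamber $C$, dominant or not.
In the model $S/S_C$ this says that $i^!F=0$. The torus contracts $S/S_C$ to the origin, so by the
contraction principle~\cite{dg} the $!$-direct image of $F$ to a point vanishes. As $F_{-C}$ is the structure
sheaf, this means that $\Ext^\bullet_T(F,F_{-C})=0$. By self-adjointness of the $\theta_s$ we get
$\Ext^\bullet(\cD_2,\cD_1)=0$. Thus $\cD=\cD_1\oplus\cD_2$, and $\cD_2=0$ by Lemma~\ref{indec}.
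\end{proof}

\subsection{Formality}\label{formality}
Put $\overline\CE=\CE\otimes_{H_T^\bullet}\BC$. Since $\CE$ is free over $H^\bullet_T$, we have
$\overline\CE=\Ext^\bullet_N(L,L)=\Ext^\bullet_{QS}(L,L)$.

\begin{lem}\label{formal}
The dg algebras $\on{RHom}_B(L,L)$ and $\on{RHom}_N(L,L)$ are formal.
\end{lem}

\begin{proof}
The automorphism $-1$ of $S$ induces an $R$-linear autoequivalence of $\CP^\vee$ preserving the labels. By
Proposition~\ref{unique} it is isomorphic to the identity. We take the degree zero part of such an isomorphism.
Its square is a scalar, which we normalize to 1. This makes $L$ equivariant under $\{\pm1\}$, with trivial action
on $\CE$ and $\overline\CE$. So we may replace $B$ and $N$ by their products with $\{\pm1\}$.

Let $\Psi\to Y=S/S_C$ be the quotient of the Heisenberg group of $S$ by $S_C$, for a dominant $C$. It is a
$\BG_a$-torsor with an action of $B\times\BG_m$, where $\BG_m$ acts on the center $\BG_a$ with weight 2. Fourier
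transform along the center identifies our $B\times\{\pm1\}$-equivariant category with a full subcategory of the
$B\times\BG_m$-equivariant $D$-modules on $\Psi$. This is the subcategory where the central vector field is
invertible. It is also the quotient by the complexes pulled back from $Y$. Over a relevant orbit,
$B\times\BG_m$ has two orbits in $\Psi$. Hence the summands of $L$ are the images of IC sheaves of local systems
with finite monodromy.

We can now pass to $\ell$-adic sheaves over a finite field~\cite[\S6]{bbd}, and take these IC sheaves pure of
weight zero. The torus contracts $\Psi$ onto the central line, so their $!$-restrictions to this line are
pure~\cite{br}. On the line, our category is the $B\times\{\pm1\}$-equivariant category of a point. Therefore
$\Ext^k(i^!L,i^!L)$ is pure of weight $k$. The map $\CE\to\Ext^\bullet(i^!L,i^!L)$ is injective, since $\CE$
is free and the map is generically bijective. So $\CE^k$ and its quotient $\overline\CE{}^k$ are pure of
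weight $k$. A dg algebra with a Frobenius action that is pure in this sense is
formal~\cite[Appendices A and B]{pv}.
\end{proof}

\subsection{Graded versions}
We finish the proof of Theorem~\ref{main}. We claim that the eight categories in~\eqref{four} are as follows.
Here all modules are right modules, and ``f.d.''\ means that the total cohomology is finite dimensional.
\[\begin{array}{l|l|l}
\text{side of }X&\text{side of }S&\text{graded version}\\ \hline
\CC^X_\eq=K^b(\on{proj}\overline\CE)&\CC^S_\mon=\text{perfect dg }\overline\CE\text{-modules}&K^b(\on{proj}^\BZ\overline\CE)\\
\widehat\CC^X_\eq=D^b(\on{mod}\overline\CE)&\widehat\CC^S_\mon=\text{f.d.\ dg }\overline\CE\text{-modules}&D^b(\on{mod}^\BZ\overline\CE)\\
\CC^X_\mon=D^b_{\rm f.d.}(\on{mod}\widehat\CE)&\CC^S_\eq=\text{f.d.\ dg }\CE\text{-modules}&D^b_{\rm f.d.}(\on{mod}^\BZ\CE)\\
\widehat\CC^X_\mon=D^b(\on{mod}\widehat\CE)&\widehat\CC^S_\eq=\text{perfect dg }\CE\text{-modules}&D^b(\on{mod}^\BZ\CE)
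\end{array}\]

For dominant $\nu$, the higher $\fn$-cohomology of weight $\nu-\rho$ vanishes on locally $\fn$-nilpotent modules.
So $P$ corepresents a conservative $t$-exact functor on the derived category of monodromic $A$-modules.
By~\eqref{iso}, $\CC^X_\mon$ is as stated, and its ind-objects are the torsion complexes of
$\widehat\CE$-modules. Since the global dimension is finite, $\widehat\CC^X_\mon$ consists of the bounded complexes
of injective modules with finite socle. Local cohomology identifies these with $D^b(\on{mod}\widehat\CE)$.
The equivariant derived category has the compact generator $P\otimes^L_R\BC$. Its derived endomorphism algebra is
$\widehat\CE\otimes_R^L\BC=\overline\CE$. This gives the first column.

By Proposition~\ref{all}, $L$ generates both $\widehat\CC^S_\eq$ and $\CC^S_\mon$. The compact equivariant
objects are generated by the averaging of $L$ from $N$ to $B$, which is its Koszul complex over $H_T^\bullet$.
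So they are the objects $F\in\cD$ with $\dim\Ext^\bullet(L,F)<\infty$. Now the second column follows from
Lemma~\ref{formal}.

The third column maps to the first by completing and forgetting the grading, and to the second by taking the
total complex. In the second case $\langle1\rangle$ shifts the two degrees in opposite directions. The images
generate. For f.d.\ dg modules this holds because the minimal model, filtered by degree, has semisimple
subquotients. So each entry of the third column is a graded version of both categories in its row.
\hfill$\Box$

\section{Superalgebras and the models of Wan and Zhang}

We now prove Theorem~\ref{table thm}.

\subsection{Equivariant slice}\label{slice}
In every row $\sE$ is the sum of $\fh$, a trivial module, and a module $\sE_0$. For $H=\GL_m$ we have
$\sE_0=T^*\BC^m$. Otherwise $\sE_0$ is the tautological module of $H$, where we read $\SL_2$ as $\Sp_2$ and
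$\PGL_2$ as $\SO_3$. The general $H$-orbit in $\fh\oplus\sE_0$ is closed and free. By classical invariant theory
the quotient is an affine space. Thus $X$ is strongly tempered as soon as the finite map $\sE\ds H\to\fc$ has
degree one. To see this we compare the degrees of the basic invariants, normalized so that $\fg^*$ has
degree one.

In rows 1--5 let $e$ have type $(a,1^k)$. Then $\fh$ has degree 1 and $\sE_0$ has degree $(a+1)/2$. The trivial
summand is the Kostant slice of $\mathfrak{gl}_a$, $\mathfrak{so}_a$ or $\mathfrak{sp}_a$. The basic invariants of
$(x,v)\in\fh\oplus\sE_0$ are those of $x$, and the pairings of $v$ with $x^iv$ for $0\le i<k$, of degree $a+1+i$.
For $\GL_m$ one pairs the covector with the vector. In the symplectic case $i$ is odd. In the orthogonal case
$i$ is even, and for odd $k$ the last pairing is replaced by the Pfaffian $v\wedge x^{(k-1)/2}$, of degree
$(a+k)/2$. Altogether we get the degrees of $G$.

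In rows 6--12 the degrees $(d,d';\ldots)$ of $\fh$, of $\sE_0$ and of the trivial summands are
\begin{gather*}
(1,\tfrac52;2),\quad(1,3;2),\quad(1,1;\varnothing),\quad(2,3;2,3),\\
(3,5;2,4),\quad(3,5;2,4,6),\quad(5,9;2,6,8,12).
\end{gather*}
The invariants of $\fh\oplus\sE_0$ have degrees $2,6$ in row 6, and $2d,d+d',2d'$ in rows 7--12. Again we get the
degrees of $G$.

Let $\eta=(\eta_1,\eta_2,\ldots)$ be a cocharacter of $H$ with $j$ nonzero coordinates. Its centralizer is a
product of general linear groups of total rank $j$, acting trivially on $\sE_0^\eta$, and a smaller group of the
same type as $H$. Hence $(\fh\oplus\sE_0)^\eta\ds Z_H(\eta)$ has dimension $j+\dim\sE_0^\eta=\dim\sE_0-j$. The map
$\sE^\eta\ds Z_H(\eta)\to\sE\ds H$ is finite~\cite{lu2}, so $\pi(\sE^\eta)$ has codimension $j$.
Therefore the walls are the $W$-conjugates of the images of $\pm(1,0,\ldots,0)$. Explicitly, they are:
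\begin{itemize}
\item $\pm(\epsilon_i+\epsilon'_j)$ in row 1, and $\pm\epsilon_i\pm\epsilon'_j$ in rows 2--5, in the standard
coordinates of the two factors;
\item the sums of a short coroot of $\mathrm G_2$ and a coroot of $\SL_2$, in row 6;
\item the minuscule coweights that are the weights of $S$, in rows 7--12.
\end{itemize}
None of them is proportional to a coroot.

We have $\Sigma\cong\sE_0$ when $\lambda_0\ne0$, and $\Sigma=0$ otherwise. In the first case
$\langle\lambda_0,\chi\rangle\equiv\frac12\sum_i\eta_i$ modulo $\BZ$ for every cocharacter $\chi$ of $T$ conjugate
to $\eta$. So all the walls and all the relevant orbits are $\lambda_0$-integral.

\subsection{Linear side}
The representations $S$ are multiplicity free~\cite{kn2}, and their general stabilizers are connected. These
stabilizers are products of a torus and a classical group in rows 1--5, where the stabilizer of a vector in a
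symplectic group may also occur. They are isomorphic to Levi subgroups of $\mathrm G_2$ and of $\Spin_7$ in rows
6 and 7. In rows 8--12 they are $\BG_m^2$, $\SL_3^2$, $\SL_5$, $\SL_6$ and $\mathrm E_6$. So $S$ is hyperspherical.

Outside rows 4--6 the weights of $S$ are exactly the walls found in \S\ref{slice}, each with multiplicity one.
In rows 4--6 we use the standard coordinates, in row 6 taking the short coroots of $\mathrm G_2$ to its short
roots. The only additional weights are then the halves of the long roots of the symplectic factor of $G^\vee$.
They correspond to the roots of $G$ that are not $\lambda_0$-integral. So $S$ is thin and is matched with
$(X,\lambda_0)$. Part (a) now follows from Theorem~\ref{main}.

For (d), note that $W_{\lambda_0+\lambda}$ is the Weyl group of $Z_{G^\vee}(g)^\circ$. A wall is
$(\lambda_0+\lambda)$-integral iff it is a weight of $S^g$. So the two sides are matched, and by \S\ref{setup}
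it remains to check that $S^g$ is admissible. The relevant points of $S^g/\ell^g$ are the $g$-fixed relevant
points of $S/\ell$. They form finitely many orbits of $Z_{B^\vee}(g)$. Their stabilizers are centralizers of a
semisimple element in connected solvable groups, so they are connected.

\subsection{Components and Weyl group modules}
By~\eqref{iso} and Proposition~\ref{all}, the projective cover of a simple $QX$-module $L_i$ corresponds to a
simple $QS$-module $L_i^\vee$, and this is a bijection. It is canonical by the uniqueness in
Proposition~\ref{unique}. Composing it with the bijections of \S\ref{simples}, we get (b).

For (c), we identify the two Grothendieck groups with $H(\Lambda_X)$ and $H(\Lambda_S)$. Characteristic cycles
commute with convolution~\cite[Theorem 6.5.4]{ks}. The characteristic cycle of the costandard object is the
element $s$ of the convolution algebra in~\cite[Theorem 3.4.1]{cg}. So for integral $s$, the wall-crossing functor
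acts on $H(\Lambda_X)$ by $1+s$, and the functor $\theta_s$ of \S\ref{linear side} acts on $H(\Lambda_S)$ by $s-1$.

The split Grothendieck group of $\CP$ is $H(\Lambda_X)^*$. Fix a dominant chamber $C$, and let $p_i$ be the parity
of $\Ext^\bullet(F_C,L_i^\vee)$. We send the projective cover of $L_i$ to $(-1)^{p_i}[L_i^\vee]$. This is an
isomorphism $H(\Lambda_X)^*\to H(\Lambda_S)$. By Proposition~\ref{right} an integral $\theta_s$ reverses the
parity. Hence our isomorphism takes $1+s$ to $-(s-1)$, that is, it takes $s$ to $-s$.

Let $s$ be anomalous. Then $s\nu_0$ is again dominant and lies in $\nu_0+X^*(T)$. The bimodule corresponding to
$\Delta_R(s\nu_0)$ realizes the clean intertwining functor. It is an exact $s$-semilinear autoequivalence of $\CO$
taking $M_\nu$ to $M_{s\nu}$. Like $\nabla_s$ on the linear side, it acts on the labels by $s$. By
Proposition~\ref{unique} these two functors correspond under~\eqref{iso}. Since $\nabla_s$ preserves the parity,
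our isomorphism takes $s$ to $s$. This proves (c), and completes the proof of Theorem~\ref{table thm}.
\hfill$\Box$

\end{document}
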